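\documentclass[11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{question}{Question}

\theoremstyle{definition}
\newtheorem{example}[lem]{Example}
\newtheorem{remark}[lem]{Remark}

\numberwithin{equation}{subsection}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\per}{per}
\newcommand{\abs}[1]{\left| #1 \right|}
\def\co{\colon\thinspace}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\K{\mathbb{K}}
\def\CP{\mathbb{CP}}
\def\bD{\mathbb{D}}
\def\cA{\mathcal{A}}
\def\cV{\mathcal{V}}
\def\w{\omega}
\def\vp{\varphi}
\def\eps{\epsilon}

\begin{document}

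\title[Lagrangian lens spaces by deflection]{Constructing Lagrangian lens spaces and spheres in six-manifolds by deflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abreu, Borman and McDuff deflect probes in order to displace toric fibers. We turn their deflection into a cut and paste operation on closed Lagrangian submanifolds. With it we show that every symplectic six-manifold in which $\w$ and $c_1$ are linearly independent on $\pi_2$ contains infinitely many pairwise disjoint Lagrangian lens spaces. Hence the number of disjoint Lagrangian rational homology spheres in a projective threefold need not be bounded: it is infinite already for the Segre threefold $\CP^1\times\CP^2$. If the manifold is closed and the spherical periods of $(\w,c_1)$ are dense in $\R\times\Z$, the lens spaces can be taken to be spheres. We also determine which closed simply connected six-manifolds contain Lagrangian rational homology spheres of arbitrarily small displacement energy.
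\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}

\subsection{Introduction}

Throughout, $(M^{2n},\w)$ is a connected symplectic manifold without boundary, not necessarily compact, and Lagrangian submanifolds are closed, connected and embedded. The \emph{displacement energy} $e(L)$ of a Lagrangian $L$ is the infimum of $\int_0^1(\max H_s-\min H_s)\,ds$ over the compactly supported Hamiltonians $H$ whose time one map moves $L$ off itself.

A Lagrangian torus always has a continuum of disjoint Lagrangian neighbors. A Lagrangian with $b_1=0$, on the other hand, meets every Lagrangian that is $C^1$-close to it. One can therefore hope to measure the size of $M$ by the number of pairwise disjoint Lagrangian spheres, or homology spheres, that it contains. This problem was raised by Seidel \cite{Se14}. He singles out the case $n=3$, where disjoint spheres arise from nodal degenerations of projective threefolds and are the input for the conifold transitions of \cite{STY02}. When $n$ is even the intersection form bounds their number by $b_n(M)$, but when $n$ is odd it says nothing. Seidel proves that the number of disjoint spin Lagrangian $\K$-homology spheres is bounded in a finite type Liouville manifold with $c_1=0$ that has a dilation over the field $\K$ \cite[Theorem 1.4]{Se14}.

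The known constructions in dimension six depend on special features of the ambient manifold. Audin--Lalonde--Polterovich \cite{ALP94} found a Lagrangian sphere in $\C^2\times\CP^1$, and Corti--Smith \cite{CoS05} found a nullhomologous one in a projective threefold. Tropical curves give rational homology spheres in toric threefolds \cite{Mi19}, and Mak--Ruddat \cite{MR20} use them to fit $354$ disjoint ones into a mirror quintic. Recently Keating--Smith--Wemyss \cite[Proposition 6.11]{KSW26} produced a compact symplectic six-manifold with infinitely many disjoint Lagrangian spheres. It is built from torus fibrations, and the spheres are kept apart by irrational fluxes. This leaves the following case of Seidel's problem, to which we know no earlier answer.

\begin{question}
Can a smooth projective threefold, with a K\"ahler form in an integral class, contain infinitely many pairwise disjoint Lagrangian rational homology spheres?
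\end{question}

We show that it can, and that this is the usual situation. Among simply connected threefolds it happens whenever $c_1\neq0$ and the polarization is not proportional to $c_1$. The reason has nothing to do with algebraic geometry: it is enough that $M$ contain two spheres on which $\w$ and $c_1$ are not proportional.

\subsection{Main results}

Our hypotheses are all expressed in terms of the \emph{period group}
$$
\Pi(M):=\bigl\{(\w(A),c_1(A)) : A\in\pi_2(M)\bigr\}\subset\R\times\Z .
$$
We describe the method and the results here; the formal statements come in the later sections.

\subsubsection{The method of deflection}

A probe \cite{Mc11} is a line segment in a moment polytope whose preimage is the product of a disc and a torus. In \cite{ABM14} a probe is cut where it crosses an auxiliary probe, and is then continued in a new position. The two pieces are joined by taking a Hamiltonian isotopy of the reduced space of the auxiliary probe and multiplying its Hamiltonian by a cutoff function of the transverse action variables. Since these variables are conserved, any isotopy, however long, fits into an arbitrarily thin slab.

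We apply this idea to a closed Lagrangian in a product $N\times\bD$, where $N$ is a symplectic four-manifold and $\bD$ is a small disc. The slab is the product of $N$ with an annulus in $\bD$. There are three ingredients.
\begin{itemize}
\item[(a)] Theorem~\ref{t:deflect}: if a Lagrangian crosses the slab in a {\bf neck} with cross section $K\subset N$, then it can be cut there and reglued by any Hamiltonian diffeomorphism of $N$ that preserves $K$.
\item[(b)] Proposition~\ref{p:shear}: if $(ph,p)$ is a period of $N$ and $h>0$ is small, then a Hamiltonian diffeomorphism of $N$ {\bf shears} a Chekanov torus of size $h$ by $p$. The bound on $h$ depends only on a finitely generated group containing this period.
\item[(c)] Lemma~\ref{l:carrier}: any finitely many periods of a six-manifold that have positive area are carried by an embedded product $N\times\bD$.
\end{itemize}
We start from a copy of $S^2\times S^1$ in a Darboux ball. Regluing it by the shear turns it into the lens space $L(p,1)$. The same procedure gives circle bundles over orientable surfaces of any genus; see Theorem~\ref{t:main}.

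\subsubsection{Examples}

\begin{itemize}
\item {\it Lens spaces.} If $\Pi(M^6)$ spans $\R^2$, then $M$ contains infinitely many pairwise disjoint Lagrangian lens spaces (Theorem~\ref{t:lens}). In particular this holds for every simply connected projective threefold in which $[\w]$ and $c_1$ are linearly independent (Corollary~\ref{c:proj}), which answers the Question.
\smallskip

\item {\it The Segre threefold.} The manifold $\CP^1\times\CP^2\subset\CP^5$ contains a Lagrangian $L(p,1)$ for every large $p$. It also contains an infinite disjoint family that consists, for each field $\K$, of $\K$-homology spheres with at most one exception (Example~\ref{x:segre}).
\smallskip

\item {\it Spheres.} If $M^6$ is closed and $\Pi(M)$ is dense in $\R\times\Z$, then $M$ contains infinitely many pairwise disjoint Lagrangian spheres (Theorem~\ref{t:spheres}). So the behavior found in \cite{KSW26} occurs for a generic class $[\w]$ on \emph{every} closed simply connected six-manifold with $b_2\ge3$ and primitive $c_1$ (Corollary~\ref{c:generic}). The toric Fano threefold of Example~\ref{x:toric} is one instance.
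\end{itemize}

\subsubsection{General results}

The displacement energies in all these families tend to zero. Theorem~\ref{t:gap} shows that our hypothesis is the right one for this: a closed simply connected six-manifold contains Lagrangian rational homology spheres of arbitrarily small displacement energy if and only if $[\w]$ and $c_1$ are linearly independent.

For the same reason the method has definite limits. We do not decide whether the number of disjoint rational homology spheres is bounded in monotone or Calabi--Yau manifolds, or in Liouville domains. Nor do we decide whether the number of disjoint \emph{spheres} is bounded when $[\w]$ is rational; see Remark~\ref{r:limits}.

The closest earlier result to ingredient (b) is due to Chekanov--Schlenk \cite[Theorem 1.5]{CS16}. They discovered that a small product torus can be shifted by the amount $\w(A)-c_1(A)h$, and Lemmas~\ref{l:tubes} and~\ref{l:shift} are a version of their result that keeps track of parametrizations. When $[\w]$ is rational and not proportional to $c_1$, their bound on $h$ is uniform only over a cyclic group of classes, and this would not be enough for us. For toric manifolds such shifts come from the symmetric probes of \cite{ABM14}, as was shown by Brendel \cite{Br25}; see also Schmitz \cite{Sc24}.

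\subsubsection{Organization of the paper}

Section~\ref{s:neck} introduces necks and their deflection, and describes the Lagrangian that we deflect. Section~\ref{s:shear} explains the shear, first for a toric example and then in general. In \S\ref{s:apps} we state the general existence theorem and deduce the results above from it. The proofs of Theorem~\ref{t:deflect}, Proposition~\ref{p:shear} and Theorem~\ref{t:main} are collected in \S\ref{s:proofs}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deflecting a neck}\label{s:neck}

\subsection{Conventions}

We write $\T=\R/\Z$. Each factor of $\C^k$ carries the form $\w_0=\frac1\pi\,dx\wedge dy$, so that the open disc $\bD(a)=\{\abs z^2<a\}$ has area $a$, and $\w_0=dI\wedge d\vp$ where $z=\sqrt I\,e^{2\pi i\vp}$. The group $\Ham(N)$ consists of the time one maps of compactly supported Hamiltonians on $N$.

For $g\ge0$ and $p\ge1$, let $Y_{g,p}$ be the total space of the oriented circle bundle of Euler number $p$ over the closed oriented surface of genus $g$. Thus $Y_{0,p}=L(p,1)$ and $Y_{0,1}=S^3$. We disregard the orientation of $Y_{g,p}$, so the sign of the Euler number plays no role. Since $\Pi(M)$ is the image of a subgroup of $H_2(M;\Z)$, it is finitely generated when $M$ is closed.

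\subsection{The definition and the regluing method}

Let $N$ be a symplectic manifold, and let $w$ be the coordinate on the second factor of $N\times\bD(\delta)$.

\begin{defn}\label{d:neck}
Let $K\subset N$ be a Lagrangian and let $0<\rho_1<\rho_2<\sqrt\delta$. A Lagrangian $L\subset N\times\bD(\delta)$ has a {\bf neck} with {\bf cross section} $K$ if
$$
L\cap\{\rho_1\le\abs w\le\rho_2\}=K\times[\rho_1,\rho_2],
$$
where the interval lies on the real axis. For a fixed $\rho\in(\rho_1,\rho_2)$, the {\bf halves} of $L$ are
$$
L_-=L\cap\{\abs w\le\rho\}\quad\mbox{and}\quad L_+=L\cap\{\abs w\ge\rho\}.
$$
They are compact manifolds whose boundaries are identified with $K$.
\end{defn}

\begin{thm}\label{t:deflect}
Suppose that $L\subset N\times\bD(\delta)$ has a neck with cross section $K$, and that $\phi\in\Ham(N)$ satisfies $\phi(K)=K$. Then $N\times\bD(\delta)$ contains a Lagrangian $L_\phi$ diffeomorphic to the manifold obtained by gluing $L_-$ to $L_+$ along $\phi|_K$.
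\end{thm}

The proof is in \S\ref{ss:pfdeflect}. Notice that $\delta$ does not depend on $\phi$. The usual Lagrangian suspension of an isotopy \cite{ALP94} takes up an area in the $w$-plane comparable to the Hofer length of the isotopy. Here, as for the extended probes of \cite{ABM14}, the suspension winds around an annulus and takes up no extra room.

\subsection{Example: the product of a surface and a circle}\label{ss:model}

Let $B\subset\C^2$ be an open ball centered at $0$, and fix $r>0$ less than its radius. Put $\mathbf e(\theta)=(\cos2\pi\theta,\sin2\pi\theta)\in\R^2$. For small $h>0$ the map
\begin{equation}\label{e:kh}
k_h\co\T^2\to B,\qquad k_h(\theta,\vp)=\bigl(r+\sqrt h\,e^{2\pi i\vp}\bigr)\,\mathbf e(\theta),
\end{equation}
parametrizes a Lagrangian torus $K_h$, the Chekanov torus \cite{Ch96}. It is the cross section of a neck in a familiar Lagrangian.

\begin{lem}\label{l:model}
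Let $g\ge0$ and $\delta>0$. For all sufficiently small $h>0$ there is a Lagrangian $L\subset B\times\bD(\delta)$ that has a neck with cross section $K_h$ and the following property. There are compact oriented surfaces $\Sigma_\pm$, each with boundary $\T$ and of total genus $g$, and diffeomorphisms $\Sigma_\pm\times\T\to L_\pm$ that restrict to $k_h$ on the boundary.
\end{lem}

\begin{proof}
Choose $0<\rho_0<\rho_1<\rho_2<\rho_3<\sqrt\delta$ and a closed connected surface
$$
\Sigma\subset(B\cap\R^2)\times(0,\sqrt\delta)\subset\R^3
$$
of genus $g$ whose intersection with $\{\rho_0\le q_3\le\rho_3\}$ is the cylinder $\{r\,\mathbf e(\theta)\}\times[\rho_0,\rho_3]$. Let $\nu$ be the outward unit normal of $\Sigma$, and define
$$
L=\bigl\{q+z\,\nu(q) : q\in\Sigma,\ \abs z^2=h\bigr\}\subset\C^3 .
$$
Write $z=x+iy$. For small $h$ the real part $q+x\nu(q)$ determines $q$ and $x$, and the imaginary part then determines $y$. Hence $L$ is an embedded copy of $\Sigma\times\T$, and it lies in $B\times\bD(\delta)$. The form $\sum_j y_j\,dx_j$ pulls back to $y\,\nu\cdot d(q+x\nu)=y\,dx$, which is closed on $\Sigma\times\{\abs z^2=h\}$. So $L$ is Lagrangian.

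On the cylinder $\nu=(\mathbf e(\theta),0)$, so that the corresponding part of $L$ is $K_h\times[\rho_0,\rho_3]$. If $\sqrt h<\min(\rho_1-\rho_0,\rho_3-\rho_2)$, the rest of $L$ misses $\{\rho_1\le\abs w\le\rho_2\}$. We take for $\Sigma_\pm$ the two pieces into which the plane $q_3=\rho$ cuts $\Sigma$.
\end{proof}

\begin{remark}\label{r:bundle}
If $\phi\circ k_h(\theta,\vp)=k_h(\theta,\vp+p\theta)$ with $p\ge1$, then $L_\phi$ consists of two trivial circle bundles joined by a clutching function of degree $p$. Therefore $L_\phi\cong Y_{g,p}$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Shearing small Lagrangian tori}\label{s:shear}

\subsection{A toric example}

The following picture is not used in the proofs, but it shows where the shears come from. Let $N=S^2\times S^2$ have moment polytope $[0,\ell]\times[0,a]$ with $\ell>a$. The segments of direction $(0,1)$ or $(1,1)$ that run from the bottom edge to the top edge are symmetric probes. Their reflections are
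$$
(x_1,x_2)\mapsto(x_1,\,a-x_2)\quad\mbox{and}\quad(x_1,x_2)\mapsto(x_1+a-2x_2,\,a-x_2).
$$
By \cite{ABM14} each is realized near its probe by a Hamiltonian diffeomorphism. Applying the second and then the first carries the fiber over $(b,h)$ to the fiber over $(b+a-2h,h)$, and shears it by $2$. Here $(a,2)$ is the period of the second factor.

Thus a period $(a,c)$ should shift a torus of size $h$ by $a-ch$ and shear it by $c$. If we combine several periods so that the shifts cancel, the torus comes back to its original position with a nontrivial shear.

\subsection{The general statement}

\begin{prop}\label{p:shear}
Let $N$ be a connected symplectic four-manifold, let $B\subset N$ be a Darboux ball, and define $k_h$ by \eqref{e:kh}. For every finitely generated subgroup $\Pi_0\subset\Pi(N)$ there is $h_0>0$ with the following property. If $0<h<h_0$ and $(ph,p)\in\Pi_0$, then there is $\phi\in\Ham(N)$ such that
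$$
\phi\circ k_h(\theta,\vp)=k_h(\theta,\vp+p\theta).
$$
\end{prop}

The proof is in \S\ref{ss:pfshear}.

\begin{remark}
The order of the quantifiers matters. A single class $A$ gives a shift for all $h$ below some threshold that depends on $A$. But we need the particular value $h=\w(A)/c_1(A)$, and there is no reason for it to lie below this threshold. We therefore write $A$ as a long sum of generators, and order the terms so that the torus stays in a fixed compact family while it is being shifted.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lagrangian circle bundles in six-manifolds}\label{s:apps}

\subsection{The existence theorem}

\begin{thm}\label{t:main}
Let $(M,\w)$ be a connected symplectic six-manifold, let $\Pi_0\subset\Pi(M)$ be a finitely generated subgroup, and let $g\ge0$ and $\delta>0$. There is $h_0>0$ such that for every $(a,p)\in\Pi_0$ with
$$
0<a<h_0\,p
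$$
the manifold $M$ contains a Lagrangian $L\cong Y_{g,p}$ with $e(L)\le\delta$.
\end{thm}

The proof is in \S\ref{ss:pfmain}. Because $M$ is allowed to be open, the theorem can be applied again in the complement of the Lagrangians that it has already produced.

\begin{lem}\label{l:remove}
Let $Z\subset M^6$ be a finite disjoint union of Lagrangians. Then $M\smallsetminus Z$ is connected and $\Pi(M\smallsetminus Z)=\Pi(M)$. Moreover, the displacement energy in $M$ of a Lagrangian $L\subset M\smallsetminus Z$ is at most its displacement energy in $M\smallsetminus Z$.
\end{lem}

\begin{proof}
As $Z$ has codimension three, generic paths and generic $2$-spheres miss it. A compactly supported Hamiltonian on $M\smallsetminus Z$ extends by zero to $M$.
\end{proof}

\subsection{Lens spaces and projective threefolds}

\begin{thm}\label{t:lens}
Let $M$ be a connected symplectic six-manifold such that $\w$ and $c_1$ are linearly independent on $\pi_2(M)$. Then $M$ contains pairwise disjoint Lagrangians $L_1,L_2,\dots$ with $L_j\cong L(p_j,1)$, $p_j\to\infty$ and $e(L_j)\to0$.
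\end{thm}

\begin{proof}
By hypothesis $\Pi(M)$ contains a lattice $\Pi_0\subset\R^2$ of rank two. Suppose that $L_1,\dots,L_{j-1}$ have been found. By Lemma~\ref{l:remove} we may apply Theorem~\ref{t:main} to their complement, with this $\Pi_0$, with $g=0$ and with $\delta=1/j$. The open cone $\{(a,p):0<a<h_0p\}$ contains lattice points with $p>j$, and any of them gives $L_j$.
\end{proof}

\begin{cor}\label{c:proj}
Let $M$ be a simply connected smooth projective threefold, and let $\w$ be a K\"ahler form such that $[\w]$ and $c_1$ are linearly independent in $H^2(M;\R)$. Then $(M,\w)$ contains infinitely many pairwise disjoint Lagrangian rational homology spheres, no two of which are homotopy equivalent.
\end{cor}

\begin{proof}
By the Hurewicz theorem $\pi_2(M)=H_2(M;\Z)$, so Theorem~\ref{t:lens} applies. Pass to a subsequence along which $p_j$ is strictly increasing.
\end{proof}

\begin{example}\label{x:segre}
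Give $\CP^1\times\CP^2$ the K\"ahler form induced by the Segre embedding, so that the lines in both factors have area $1$. Their periods are $(1,2)$ and $(1,3)$, and hence $\Pi=\Z^2$. Taking $(a,p)=(1,p)$ in Theorem~\ref{t:main}, we find a Lagrangian $L(p,1)$ for every sufficiently large $p$. The same is true in the complement of finitely many Lagrangians, so in Theorem~\ref{t:lens} the $p_j$ can be chosen to be distinct primes. Then $L_j$ is a $\K$-homology sphere unless $\K$ has characteristic $p_j$. Thus the bound of \cite{Se14} has no analog for projective threefolds, over any field.
\end{example}

\begin{example}
Blow up any symplectic six-manifold at two points, with different sizes $a_1\ne a_2$. The lines in the exceptional divisors have periods $(a_1,2)$ and $(a_2,2)$, so Theorem~\ref{t:lens} applies to the result.
\end{example}

\subsection{Spheres}

\begin{thm}\label{t:spheres}
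Let $M$ be a connected symplectic six-manifold such that $\Pi(M)$ is finitely generated and dense in $\R\times\Z$. For any sequence of integers $g_j\ge0$ and $p_j\ge1$ there are pairwise disjoint Lagrangians $L_j\cong Y_{g_j,p_j}$ in $M$ with $e(L_j)\to0$. In particular $M$ contains infinitely many pairwise disjoint Lagrangian spheres.
\end{thm}

\begin{proof}
Argue by induction as in Theorem~\ref{t:lens}, now with $\Pi_0=\Pi(M)$ and $g=g_j$. Whatever the value of $h_0$, density gives a period $(a,p_j)$ with $0<a<h_0p_j$.
\end{proof}

\begin{cor}\label{c:generic}
Let $M$ be a closed simply connected symplectic six-manifold such that $c_1$ is primitive in $H^2(M;\Z)$. If $[\w]$ does not lie in $\R c_1+\R\xi$ for any integral class $\xi$, then $M$ contains infinitely many pairwise disjoint Lagrangian spheres. When $b_2(M)\ge3$ this condition excludes only countably many proper subspaces of $H^2(M;\R)$.
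\end{cor}

\begin{proof}
The map $c_1\co H_2(M;\Z)\to\Z$ is onto, so $\Pi(M)$ is dense in $\R\times\Z$ as soon as $\w(\ker c_1)$ is dense in $\R$. If it is not dense then it is cyclic, and so $\w|_{\ker c_1}$ is a real multiple of an integer valued homomorphism. Since $\ker c_1$ is a direct summand, this homomorphism extends to an integral class $\xi$, and then $[\w]\in\R c_1+\R\xi$.
\end{proof}

\begin{example}\label{x:toric}
Let $F_1$ be the first Hirzebruch surface. Choose a toric K\"ahler form on $\CP^1\times F_1$ for which the exceptional curve of $F_1$ has area $1$, the fiber of $F_1$ has area $a$, and the factor $\CP^1$ has area $a'$. The period group is generated by $(1,1)$, $(a,2)$ and $(a',2)$. It is dense in $\R\times\Z$ whenever $a-2$ and $a'-2$ are rationally independent. Such forms come arbitrarily close to the monotone one, which has $a=a'=2$.
\end{example}

\subsection{When there is an energy gap}

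We quote two results about a Lagrangian $L$ in a closed symplectic manifold $M$.
\begin{itemize}
\item (Chekanov \cite{Ch98}.) For any compatible almost complex structure $J$, the energy $e(L)$ is at least the smallest area of a nonconstant $J$-holomorphic sphere in $M$ or disc with boundary on $L$.
\item (Fukaya--Oh--Ohta--Ono \cite[Theorem K]{FOOO09}.) If $L$ is relatively spin, $H^2(L;\Q)=0$, and the Maslov index vanishes on $\pi_2(M,L)$, then $L$ is nondisplaceable.
\end{itemize}

\begin{thm}\label{t:gap}
A closed simply connected symplectic six-manifold contains Lagrangian rational homology spheres of arbitrarily small displacement energy if and only if $[\w]$ and $c_1$ are linearly independent in $H^2(M;\R)$.
\end{thm}

\begin{proof}
If they are independent, use Theorem~\ref{t:lens}. Suppose that they are dependent, and let $L$ be a Lagrangian rational homology sphere. Since $H^1(L;\R)=0$, the map $H^2(M,L;\R)\to H^2(M;\R)$ is injective. It sends the Maslov class $\mu$ to $2c_1$ and the relative area class to $[\w]$.

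If $c_1=0$ it follows that $\mu=0$. As an orientable three-manifold, $L$ is spin, and so it is nondisplaceable by \cite{FOOO09}. Otherwise $[\w]=\lambda c_1$ with $\lambda\neq0$, and the relative area class is $\lambda\mu/2$. The Maslov index is even because $L$ is orientable. Therefore all areas of discs and spheres lie in $\lambda\Z$, and $e(L)\ge\abs\lambda$ by \cite{Ch98}.
\end{proof}

\begin{remark}\label{r:limits}
Suppose that $M$ is closed and $[\w]$ is integral. If $\pi_1(L)$ has finite order $p$, then the area of any disc with boundary on $L$ lies in $\frac1p\Z$, so that $e(L)\ge1/p$ by \cite{Ch98}. Hence for a rational class the condition $e(L_j)\to0$ in Theorem~\ref{t:lens} forces $p_j\to\infty$. An infinite disjoint family of spheres in a projective threefold, if there is one, cannot consist of small Lagrangians such as ours.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
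\section{Proofs of the results about deflection}\label{s:proofs}

We first prove Theorem~\ref{t:deflect} and Proposition~\ref{p:shear}. The Lagrangian of Theorem~\ref{t:main} is then built in three stages.
\begin{description}
\item[Stage 1] Embed a product $N\times\bD(\eps)$ in $M$ such that $\Pi_0\subset\Pi(N)$.
\item[Stage 2] Place the Lagrangian of Lemma~\ref{l:model} in $N\times\bD(\delta)$, and find a Hamiltonian diffeomorphism of $N$ that shears the cross section of its neck.
\item[Stage 3] Deflect the neck, and displace the resulting Lagrangian in the disc factor.
\end{description}

\subsection{Proving Theorem~\ref{t:deflect}: deflection}\label{ss:pfdeflect}

Let $H_s$, $s\in[0,1]$, be a compactly supported Hamiltonian on $N$ with time one map $\phi$. Pick $\rho'\in(\rho_1,\rho)$ and a smooth function $\chi\co\R\to[0,1]$ with $\chi(t)=0$ for $t\le\rho_1^2$ and $\chi(t)=1$ for $t\ge\rho'^2$. Consider the Hamiltonian
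$$
G_s(x,w)=\chi(\abs w^2)\,H_s(x)
$$
on $N\times\bD(\delta)$. It Poisson commutes with $\abs w^2$ and has compact support on each level set of $\abs w^2$. So its flow exists for all $s\in[0,1]$, and its time one map $\Psi$ preserves $\abs w$. On the invariant open set $\{\abs w>\rho'\}$ we have $G_s=H_s$, and hence $\Psi=\phi\times\id$ there. Define
$$
L_\phi=\Psi(L_-)\cup L_+ .
$$
The first piece lies in $\{\abs w\le\rho\}$ and the second in $\{\abs w\ge\rho\}$. Because $\phi(K)=K$,
$$
L_\phi\cap\{\rho'<\abs w<\rho_2\}=K\times(\rho',\rho_2).
$$
Therefore $L_\phi$ is a smooth embedded Lagrangian. The point $x\in K=\partial L_-$ is attached to the point $\phi(x)\in K=\partial L_+$, as claimed. \qed

\subsection{Proving Proposition~\ref{p:shear}: shears}\label{ss:pfshear}

\subsubsection{Tubes}

Let $\cV=\R\times\T\times\C$, with coordinates $(u,\theta,z)$ and symplectic form $du\wedge d\theta+\w_0$. We call the circle $\{u=0,\ z=0\}$ its {\bf core}, and we write $\cA_P$ for the annulus $\{\abs u\le P,\ z=0\}$. For $b\in\R$, $k\in\Z$ and a smooth function $f\co\R\to\R$, the maps
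\begin{align*}
T_b(u,\theta,z)&=(u+b,\ \theta,\ z),\\
R_k(u,\theta,z)&=\bigl(u-k\abs z^2,\ \theta,\ e^{2\pi ik\theta}z\bigr),\\
\Lambda_f(u,\theta,x+iy)&=\bigl(u,\ \theta-\tfrac1\pi f'(u)\,y,\ x+f(u)+iy\bigr)
\end{align*}
are symplectomorphisms of $\cV$. For $R_k$ this is clear in the coordinates $(I,\vp)$, where it sends $(u,\theta,I,\vp)$ to $(u-kI,\theta,I,\vp+k\theta)$. The map $\Lambda_f$ is the lift used in symplectic folding \cite{LM95}.

A {\bf tube} in $N$ is a symplectic embedding $\iota$ of a neighborhood of the core into $N$, such that the loop $\theta\mapsto\iota(0,\theta,0)$ is contractible. We also call this loop the core of $\iota$. Choose a disc $v$ in $N$ bounded by it, and let $a$ be the area of $v$. In a symplectic trivialization of $v^*TN$, the derivative of $\iota$ along the core is a loop in $\Sp(4,\R)$. Let $m$ be its class in $\pi_1(\Sp(4,\R))=\Z$, where the loop $\mathrm{diag}(1,e^{2\pi i\theta})$ has class $1$. Adding a sphere $A$ to $v$ changes $(a,m)$ by $(\w(A),c_1(A))$. So the class
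$$
\per(\iota)=[(a,m)]\in(\R\times\Z)/\Pi(N)
$$
is well defined. If $\iota$ is defined and is an embedding near $\cA_P$, and if $\abs b\le P$, then
\begin{equation}\label{e:per}
\per(\iota\circ T_b\circ R_k)=\per(\iota)+[(b,k)].
\end{equation}
Indeed, extending $v$ by the annulus between $u=0$ and $u=b$ adds $b$ to $a$ and does not change $m$, while the derivative of $R_k$ along the core is $\mathrm{diag}(1,e^{2\pi ik\theta})$.

\subsubsection{Extending a tube}

The next lemma says that a tube can be made as long as we like without enlarging its image.

\begin{lem}\label{l:extend}
Let $U\subset\cV$ be a neighborhood of the core and let $P>0$. There is a symplectic embedding $\kappa$ of a neighborhood of $\cA_P$ into $U$ that is the identity near the core.
\end{lem}

\begin{proof}
Choose $\eta>0$ with $\{\abs u<\eta,\ \abs z^2<\eta\}\subset U$, and an integer $k>P/\eta$. Let $\beta\co\R\to[0,1]$ be smooth, equal to $0$ for $u\le\eta/3$ and to $1$ for $u\ge\eta/2$. Put
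$$
f(u)=\beta(u)\sqrt{(u-\eta/4)/k},
$$
with $f(u)=0$ for $u\le\eta/3$. The symplectomorphism $\kappa_+=R_k\circ\Lambda_f\circ R_{-k}$ is the identity near the core, and
$$
\kappa_+(u,\theta,0)=\Bigl(\bigl(1-\beta(u)^2\bigr)u+\beta(u)^2\,\tfrac\eta4,\ \ \theta,\ \ f(u)\,e^{2\pi ik\theta}\Bigr).
$$
For $0<u\le P$ the first coordinate lies in $(0,\eta/2]$, and $f(u)^2\le P/k<\eta$. Thus $\kappa_+$ maps $\cA_P\cap\{u>0\}$ into $U\cap\{u>0\}$. Let $\kappa_-$ be the conjugate of $\kappa_+$ by the symplectomorphism $(u,\theta,z)\mapsto(-u,-\theta,z)$. It maps $\cA_P\cap\{u<0\}$ into $U\cap\{u<0\}$.

Define $\kappa$ to be $\kappa_\pm$ near $\cA_P\cap\{\pm u\ge0\}$. This is a local symplectomorphism that is injective on the compact set $\cA_P$. Hence it embeds a neighborhood of $\cA_P$ in $U$.
\end{proof}

\subsubsection{Moving one tube to another}

The following is a form of the $h$-principle for isotropic circles; compare \cite{CS16}.

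\begin{lem}\label{l:tubes}
Let $\iota_0,\iota_1$ be tubes in a connected symplectic four-manifold $N$ with $\per(\iota_0)=\per(\iota_1)$. Then there is $\phi\in\Ham(N)$ such that $\phi\circ\iota_0=\iota_1$ near the core.
\end{lem}

\begin{proof}
Choose discs bounded by the two cores that give the same pair $(a,m)$, and join their centers by a path. We get a homotopy $\gamma_s\co\T\to N$, $s\in[0,1]$, from the first core to the second, with two properties. Its area is zero, and in a symplectic trivialization of $TN$ along it the derivatives of $\iota_0$ and $\iota_1$ are homotopic loops in $\Sp(4,\R)$. Neither property is affected by a homotopy relative to the ends. Since $\dim N=4$, general position lets us assume that every $\gamma_s$ is an embedding, and that $\gamma_s$ is independent of $s$ near $s=0$ and near $s=1$.

We first thicken the curves $\gamma_s$ to tubes. The symplectic frames at $\gamma_s(\theta)$ whose $\partial_\theta$-vector is $\partial_\theta\gamma_s$ form a principal bundle over $[0,1]\times\T$. Its structure group is the stabilizer $G\subset\Sp(4,\R)$ of a nonzero vector. As $\Sp(4,\R)/G=\R^4\smallsetminus\{0\}$ is $2$-connected, $G$ is connected and $\pi_1(G)\to\pi_1(\Sp(4,\R))$ is an isomorphism. Extend the frame $d\iota_0$ to a section of this bundle. At $s=1$ the section differs from $d\iota_1$ by a loop in $G$ that is contractible in $\Sp(4,\R)$, hence in $G$. So we may choose the section to equal $d\iota_0$ for $s$ near $0$ and $d\iota_1$ for $s$ near $1$.

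Take a smooth family of embeddings of a neighborhood of the core that have these frames as derivatives along the core, and that equal $\iota_0$ and $\iota_1$ for $s$ near $0$ and $1$. Apply Moser's argument with parameters; it does not change those embeddings that are already symplectic. We obtain a smooth family of tubes $\iota_s$, defined on a common neighborhood $U$ of the core, that connects the given ones.

Next we remove the flux. Let $F(s)$ be the area of the map $(s',\theta)\mapsto\gamma_{s'}(\theta)$ on $[0,s]\times\T$. Then $F(0)=F(1)=0$. Take $\kappa$ from Lemma~\ref{l:extend} for this $U$ and some $P>\max\abs F$, and set
$$
j_s=\iota_s\circ\kappa\circ T_{-F(s)} .
$$
These tubes are defined on a common neighborhood $U'=\{\abs u<\eta',\ \abs z^2<\eta'\}$ of the core. Near the core, $j_0=\iota_0$ and $j_1=\iota_1$. The cylinder swept out by the cores of $j_{s'}$, $0\le s'\le s$, is homotopic relative to its boundary to the union of two cylinders. One is swept out by the curves $\gamma_{s'}$, and the other is the image under $\iota_s\circ\kappa$ of the annulus from $u=0$ to $u=-F(s)$. Its area is therefore $F(s)-F(s)=0$.

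Differentiating in $s$, we see that the closed $1$-form $\w(\partial_sj_s,\,dj_s(\cdot))$ on $U'$ has integral zero over the core. So it is exact, with primitives that depend smoothly on $s$. Multiply these primitives by a function with compact support in $U'$ that equals $1$ near the core, and push them forward by $j_s$. The result is a compactly supported Hamiltonian on $N$ whose flow satisfies $\phi_s\circ j_0=j_s$ near the core. Take $\phi=\phi_1$.
\end{proof}

\subsubsection{Shifting by one period}

Suppose that $\iota$ is a tube that embeds a neighborhood of $\cA_P$. For $\abs b\le P$ and small $h>0$ it contains the parametrized Lagrangian tori
$$
\iota_{b,h}(\theta,\vp)=\iota\bigl(b,\ \theta,\ \sqrt h\,e^{2\pi i\vp}\bigr).
$$

\begin{lem}\label{l:shift}
Let $(a,c)\in\Pi(N)$, and let $Q>0$ satisfy $Q+\abs a<P$. There is $h_1>0$ such that for all $0<h<h_1$ and $\abs b\le Q$ there is $\phi\in\Ham(N)$ with
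\begin{equation}\label{e:shift}
\phi\circ\iota_{b,h}(\theta,\vp)=\iota_{b+a-ch,\,h}(\theta,\ \vp+c\theta).
\end{equation}
\end{lem}

\begin{proof}
Fix $b_0\in[-Q,Q]$. By \eqref{e:per}, the tubes $\iota\circ T_{b_0}$ and $\iota\circ T_{b_0+a}\circ R_c$ have the same invariant $\per$. Lemma~\ref{l:tubes} gives $\phi\in\Ham(N)$ and $\eta(b_0)>0$ such that
$$
\phi\circ\iota\circ T_{b_0}=\iota\circ T_{b_0+a}\circ R_c\quad\mbox{on }\ \bigl\{\abs u<\eta(b_0),\ \abs z^2<\eta(b_0)\bigr\}.
$$
Evaluating at $(b-b_0,\theta,\sqrt h\,e^{2\pi i\vp})$ gives \eqref{e:shift} whenever $\abs{b-b_0}<\eta(b_0)$ and $h<\eta(b_0)$. Finitely many of the intervals $\abs{b-b_0}<\eta(b_0)$ cover $[-Q,Q]$, and we let $h_1$ be the least of the corresponding numbers $\eta(b_0)$.
\end{proof}

\subsubsection{End of the proof of Proposition~\ref{p:shear}}

Put $\mathbf e^\perp(\theta)=(-\sin2\pi\theta,\cos2\pi\theta)$. Near the core, the formula
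$$
\iota'(u,\theta,z)=(r+z)\,\mathbf e(\theta)-\frac{iu}{2(r+x)}\,\mathbf e^\perp(\theta),\qquad z=x+iy,
$$
defines an embedding into $B$. It pulls $\sum_jy_j\,dx_j$ back to $y\,dx-\pi u\,d\theta$, and so it is a tube. Also $\iota'_{0,h}=k_h$.

Choose a finite generating set $S$ of $\Pi_0$ with $S=-S$. Let
$$
Q=1+\max_{(a,c)\in S}\abs a\quad\mbox{and}\quad P=2Q,
$$
and let $\iota=\iota'\circ\kappa$, where $\kappa$ is given by Lemma~\ref{l:extend} for the domain of $\iota'$ and this $P$. Now take $h_0>0$ so small that the following hold:
\begin{itemize}
\item $\iota_{0,h}=k_h$ for $0<h<h_0$;
\item $\abs c\,h_0\le1$ for each $(a,c)\in S$;
\item $h_0$ is less than the constant $h_1$ of Lemma~\ref{l:shift} for each $(a,c)\in S$.
\end{itemize}

Suppose that $0<h<h_0$ and $(ph,p)\in\Pi_0$. Write
$$
(ph,p)=\sum_{i=1}^d(a_i,c_i),\qquad(a_i,c_i)\in S,
$$
with repetitions allowed. The numbers $\sigma_i=a_i-c_ih$ satisfy $\abs{\sigma_i}\le Q$ and $\sum_i\sigma_i=0$. We can order them so that every partial sum $b_i=\sigma_1+\dots+\sigma_i$ lies in $[-Q,Q]$. Indeed, the terms not yet used have sum $-b_i$. So if $b_i\ge0$ one of them is nonpositive, while if $b_i<0$ one of them is positive, and we take such a term next.

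With $b_0=0$, Lemma~\ref{l:shift} now gives $\phi_1,\dots,\phi_d\in\Ham(N)$ such that
$$
\phi_i\circ\iota_{b_{i-1},h}(\theta,\vp)=\iota_{b_i,h}(\theta,\ \vp+c_i\theta).
$$
Since $b_d=0$ and $\sum_ic_i=p$, the composite $\phi=\phi_d\circ\dots\circ\phi_1$ satisfies $\phi\circ k_h(\theta,\vp)=k_h(\theta,\vp+p\theta)$. \qed

\subsection{Proving Theorem~\ref{t:main}: circle bundles}\label{ss:pfmain}

If no element of $\Pi_0$ has positive area, there is nothing to prove. Otherwise we can add a large multiple of such an element to each member of a generating set. So we may assume that $\Pi_0$ is generated by the periods of classes $A_1,\dots,A_l\in\pi_2(M)$ with $\w(A_i)>0$.

\subsubsection{Stage 1 for Theorem~\ref{t:main}}

We use Gromov's $h$-principle for symplectic embeddings of codimension at least four \cite[\S3.4.2]{Gr86}, \cite[Theorem 12.1.1]{EM02}. It concerns an embedding $f\co V\to M$ of a closed symplectic manifold $(V,\w_V)$ with $\dim V\le\dim M-4$. If $f^*[\w]=[\w_V]$, and if $df$ is homotopic through injective bundle maps over $f$ to a symplectic one, then $f$ is isotopic to an embedding that pulls $\w$ back to $\w_V$.

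\begin{lem}\label{l:carrier}
Let $A_1,\dots,A_l\in\pi_2(M^6)$ have positive area. There are a connected symplectic four-manifold $N$, a number $\eps>0$ and a symplectic embedding $N\times\bD(\eps)\to M$ such that $\Pi(N)$ contains the period of each $A_i$.
\end{lem}

\begin{proof}
Represent $A_i$ by an embedding $f\co S^2\to M$, and give $S^2$ an area form of total area $\w(A_i)$. A complex vector bundle of rank three over $S^2$ has a subbundle isomorphic to $TS^2$, so there is a symplectic bundle map $TS^2\to f^*TM$. It is homotopic to $df$ through injective bundle maps, because the Stiefel manifold of $2$-frames in $\R^6$ is $3$-connected. By Gromov's theorem $A_i$ is represented by an embedded symplectic sphere $C_i$. After a $C^1$-small perturbation the $C_i$ are disjoint.

The symplectic normal bundle of $C_i$ is an orthogonal sum $\nu_i\oplus\underline\C$, where $\nu_i$ is a complex line bundle and $\underline\C$ is trivial. Let $N_i$ be the image under an exponential map of a small closed disc bundle in $\nu_i$. If the discs are small enough, the $N_i$ are disjoint compact symplectic submanifolds with boundary. The normal bundle of $N_i$ is trivial, since it restricts to $\underline\C$ on $C_i$.

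For $1\le i<l$ choose disjoint embedded arcs $\tau_i$ from $\partial N_i$ to $\partial N_{i+1}$ that otherwise miss all the $N_j$. At its ends $\tau_i$ should be tangent to $N_i$ and $N_{i+1}$, transverse to their boundaries, and should leave them in the outward direction. The symplectic $4$-planes in $\R^6$ that contain a given nonzero vector form a connected set. Hence the tangent spaces at the two ends extend to a field of symplectic $4$-planes along $\tau_i$ that contain the direction of $\tau_i$. Attach an embedded $1$-handle with core $\tau_i$ that is tangent to this field. If the handles are thin enough, they are symplectic.

The union is a compact connected symplectic submanifold that retracts onto the spheres $C_i$ joined by arcs. Its normal bundle is therefore trivial. Let $N$ be its interior. The symplectic neighborhood theorem gives an embedding $N\times\bD(\eps)\to M$ for some $\eps>0$. Finally $c_1(TN)=c_1(TM)|_N$, so each $C_i$ has the same period in $N$ as in $M$.
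\end{proof}

Fix such an embedding, so that $\Pi_0\subset\Pi(N)$. Decreasing $\delta$ if necessary, we assume that $\delta<\eps/2$.

\subsubsection{Stage 2 for Theorem~\ref{t:main}}

Choose a Darboux ball $B\subset N$. Let $h_0>0$ be so small that Proposition~\ref{p:shear} holds for $\Pi_0$, and that Lemma~\ref{l:model} holds for $g$, $\delta$ and all $h<h_0$. Given $(a,p)\in\Pi_0$ with $0<a<h_0p$, put $h=a/p$. Then $p\ge1$, $0<h<h_0$ and $(ph,p)\in\Pi_0$. Lemma~\ref{l:model} gives a Lagrangian $L\subset N\times\bD(\delta)$ that has a neck with cross section $K_h$. Proposition~\ref{p:shear} gives $\phi\in\Ham(N)$ with $\phi\circ k_h(\theta,\vp)=k_h(\theta,\vp+p\theta)$.

\subsubsection{Stage 3 for Theorem~\ref{t:main}}

Theorem~\ref{t:deflect} gives a Lagrangian $L_\phi\subset N\times\bD(\delta)\subset M$, and $L_\phi\cong Y_{g,p}$ by Remark~\ref{r:bundle}.

It remains to estimate its displacement energy. Since $\delta<\eps/2$, there is a compactly supported Hamiltonian $E_s$ on $\bD(\eps)$, with Hofer length arbitrarily close to $\delta$, whose time one map displaces $\bD(\delta)$. Let $\zeta\co N\to[0,1]$ have compact support and equal $1$ near the projection of $L_\phi$ to $N$. The Hamiltonian $\zeta(x)E_s(w)$ extends by zero to $M$, and its Hofer length is no larger than that of $E_s$. Its flow moves the points of $L_\phi$ only in the disc factor, by the flow of $E_s$, and so it displaces $L_\phi$. Therefore $e(L_\phi)\le\delta$. \qed

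%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{FOOO09}

\bibitem[ABM14]{ABM14}
M.~Abreu, M.~S. Borman and D.~McDuff, \emph{Displacing Lagrangian toric fibers by extended probes}, Algebr. Geom. Topol. \textbf{14} (2014), 687--752.

\bibitem[ALP94]{ALP94}
M.~Audin, F.~Lalonde and L.~Polterovich, \emph{Symplectic rigidity: Lagrangian submanifolds}, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994, 271--321.

\bibitem[Br25]{Br25}
J.~Brendel, \emph{Hamiltonian classification of toric fibres and symmetric probes}, Algebr. Geom. Topol. \textbf{25} (2025).

\bibitem[Ch96]{Ch96}
Yu.~Chekanov, \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. \textbf{223} (1996), 547--559.

\bibitem[Ch98]{Ch98}
Yu.~Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. \textbf{95} (1998), 213--226.

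\bibitem[CS16]{CS16}
Yu.~Chekanov and F.~Schlenk, \emph{Lagrangian product tori in tame symplectic manifolds}, Comment. Math. Helv. \textbf{91} (2016); arXiv:1502.00180.

\bibitem[CoS05]{CoS05}
A.~Corti and I.~Smith, \emph{Conifold transitions and Mori theory}, Math. Res. Lett. \textbf{12} (2005), 767--778.

\bibitem[EM02]{EM02}
Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[FOOO09]{FOOO09}
K.~Fukaya, Y.-G. Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. 46, 2009.

\bibitem[Gr86]{Gr86}
M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[KSW26]{KSW26}
A.~Keating, I.~Smith and M.~Wemyss, \emph{Splitting symplectic monodromy}, arXiv:2601.20438.

\bibitem[LM95]{LM95}
F.~Lalonde and D.~McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. \textbf{141} (1995), 349--371.

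\bibitem[MR20]{MR20}
C.~Y. Mak and H.~Ruddat, \emph{Tropically constructed Lagrangians in mirror quintic threefolds}, Forum Math. Sigma \textbf{8} (2020); arXiv:1904.11780.

\bibitem[Mc11]{Mc11}
D.~McDuff, \emph{Displacing Lagrangian toric fibers via probes}, in: Low-dimensional and symplectic topology, Proc. Sympos. Pure Math. 82, Amer. Math. Soc., 2011, 131--160.

\bibitem[Mi19]{Mi19}
G.~Mikhalkin, \emph{Examples of tropical-to-Lagrangian correspondence}, Eur. J. Math. \textbf{5} (2019), 1033--1066.

\bibitem[Sc24]{Sc24}
J.~Schmitz, \emph{A counterexample to Lagrangian Poincar\'e recurrence in dimension four}, preprint, 2024.

\bibitem[Se14]{Se14}
P.~Seidel, \emph{Disjoinable Lagrangian spheres and dilations}, Invent. Math. \textbf{197} (2014), 299--359.

\bibitem[STY02]{STY02}
I.~Smith, R.~P. Thomas and S.-T. Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. \textbf{62} (2002), 209--242.

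\end{thebibliography}

\end{document}
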